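\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{The Takeuchi--Mizohata problem and complex magnetic fields}
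\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation with a smooth, bounded, complex-valued
magnetic potential. Mizohata proved in 1981 that its Cauchy problem can be well
posed in $L^2$ only if the imaginary part of the potential has bounded integrals
over straight segments. We show that this condition is not sufficient in any
dimension $d\geq2$. For Gevrey potentials it does guarantee well-posedness in the
Gevrey classes of order $s<2$, and this range is optimal. We also prove that the
problem is well posed in $L^2$ for every choice of the real part if and only if the
imaginary part has bounded integrals over all arcs that are no longer than their
radius of curvature. The negative results come from pseudomodes concentrated
along curves.
\end{abstract}
\maketitle

\section{Introduction}

A first-order term with complex coefficients can destroy the solvability of the
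Schr\"odinger equation. The problem of deciding when it does goes back to
Takeuchi \cite{Ta} and Mizohata \cite{Mi1,Mi2}. It matters for nonlinear
equations, whose linearisations contain such terms \cite{KPV,JO}. It is also the
origin of the Mizohata--Takeuchi conjecture in Fourier restriction theory
\cite{BRV}, which Cairo disproved \cite{Ca}. As far as we know, the original
question about the Cauchy problem has remained open in all dimensions $d\geq2$.

Such a first-order term amounts to a complex magnetic potential.
Krej\v{c}i\v{r}\'{\i}k, Nguyen Duc and Raymond \cite{KNR} showed that a complex
gauge, combined with a WKB phase, produces pseudomodes of the magnetic Laplacian
that are localised at a point. We carry their idea to high energies, where the
pseudomodes live along curves, and use it to answer the question.

\subsection{The problem}
Let $C_b^\infty$ be the space of smooth functions that are bounded together with
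all their derivatives, and let $D=-i\nabla$. For
\[
 \A=a+ib\,,\qquad a,b\in C_b^\infty(\R^d,\R^d)\,,
\]
the m-sectorial magnetic Laplacian of \cite{KNR} is
$\LL_\A=\sum_j(D_j-A_j)^2$, with domain $H^2(\R^d)$. We study the Cauchy problem
\begin{equation}\label{CP}
 i\partial_tu=\LL_\A u\,,\qquad u(0)=u_0\,.
\end{equation}
A \emph{solution on $[0,T]$} is a function $u\in C([0,T],L^2(\R^d))$ satisfying
\eqref{CP} in the sense of distributions. The problem is \emph{well posed in
$L^2$} if $-i\LL_\A$ generates a strongly continuous semigroup. Every operator
$-\Delta+\sum_jc_j\partial_j+c_0$ with coefficients in $C_b^\infty$ differs from
some $\LL_\A$ by a bounded potential, which does not affect this property.

We write $\int_\Gamma b$ for the circulation of $b$ along an oriented curve
$\Gamma$. Mizohata \cite{Mi1,Mi2} proved that well-posedness in $L^2$ implies the
\emph{Takeuchi--Mizohata condition}
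\begin{equation}\label{TM}\tag{TM}
 \sup_{x,y\in\R^d}\Big|\int_{[x,y]}b\,\Big|<\infty\,.
\end{equation}
Ichinose \cite{Ic} obtained a necessary condition for well-posedness in
$H^\infty=\bigcap_kH^k$, in which the integral may grow like $\log(2+|x-y|)$.
Dreher \cite{Dr} studied the analogue for the Gevrey class of order $s$, with
growth $|x-y|^{1/s}$.

When $d=1$, a change of gauge shows that \eqref{TM} is sufficient. When $d\geq2$,
the classical sufficient conditions ask for more. Mizohata assumed in addition that
all derivatives of $\A$ of positive order are uniformly integrable along lines.
Doi \cite{Doi} and Kajitani and Baba \cite{KB} assumed that $b$ decays at an
integrable rate. This leaves three tasks:
\begin{enumerate}
\item[(I)] to decide whether \eqref{TM} implies well-posedness in $L^2$, or at
least in $H^\infty$;
\item[(II)] to find the Gevrey classes in which \eqref{TM} implies
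well-posedness;
\item[(III)] to find the weakest condition on $b$ alone that implies
well-posedness in $L^2$.
\end{enumerate}

\subsection{Main results}
For $s>1$, let $G_b^s$ be the class of functions such that
$\|\partial^\nu f\|_\infty\leq C^{|\nu|+1}\nu!^s$ for some $C$ and all
multi-indices $\nu$. For $\rho>0$, let $\HH^s_\rho\subset H^\infty$ be the Hilbert
space with norm $\|e^{\rho\langle D\rangle^{1/s}}u\|$. Here
$\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\|\cdot\|$ is the norm of $L^2$.

\subsubsection{The Takeuchi--Mizohata condition is not sufficient}
Our counterexamples satisfy more than \eqref{TM}, since they keep the following
quantity finite:
\[
 \|b\|_{\mathrm X}:=\sup_{x\in\R^d,\ |\omega|=1}\
 \int_\R|b(x+t\omega)\cdot\omega|\,\dd t\,.
\]

\begin{theorem}\label{T1}
Let $d\geq2$ and $\varepsilon>0$. There exist a potential
$\A\in\bigcap_{s>1}G_b^s$ with $\|\Im\A\|_{\mathrm X}\leq\varepsilon$, a number
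$\rho>0$ and a datum $u_0\in\HH^2_\rho$ such that \eqref{CP} has no solution on
$[0,T]$ for any $T>0$.
\end{theorem}

Both questions in (I) therefore have a negative answer. In particular, Ichinose's
condition is not sufficient for well-posedness in $H^\infty$.

The mechanism is that of the Hatano--Nelson ring \cite{HN}. A bounded real
potential can keep a wave of frequency $R$ in an annulus of radius $R$ and width
one. A line stays in this annulus only over a length $\OO(R^{1/2})$, so \eqref{TM}
allows a tangential imaginary potential of size $R^{-1/2}$ there. The circulating
wave is then amplified at the rate $R^{1/2}$.

A real magnetic field is not indispensable, because the amplification itself can
guide the wave.

\begin{theorem}\label{T2}
Let $d\geq2$. There exist a purely imaginary potential $\A=ib\in C_b^\infty$ with
$\|b\|_{\mathrm X}<\infty$ and a datum $u_0\in H^\infty$ such that \eqref{CP} has
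no solution on $[0,T]$ for any $T>0$.
\end{theorem}

When $d=2$, both theorems hold with $|b|$ in place of $|b\cdot\omega|$ in the
definition of $\|b\|_{\mathrm X}$. The proofs do not use \cite{Ca}, which concerns
a weighted estimate for free waves. In fact, in the plane the function $|\Im\A|$ of
Theorem~\ref{T1} is radial, and for radial weights that estimate is true
\cite{BRV}.

\begin{example}[A real-analytic potential]\label{Ex1}
On $\R^2$, the potential
\[
 \A(x)=\cos|x|\,\Big(\frac1{\langle x\rangle}-\frac i{\langle x\rangle^{3/2}}\Big)
 (-x_2,x_1)
\]
satisfies \eqref{TM}, and \eqref{CP} is not well posed in $L^2$. This is checked
in Section~\ref{SecEx}.
\end{example}

\subsubsection{The Gevrey threshold}
The next theorem requires no decay of the potential and no condition on integrals
of its derivatives.

\begin{theorem}\label{T3}
Let $1<s<2$ and let $\A\in G_b^s$ satisfy \eqref{TM}. For all $\rho,T>0$ there is
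$\rho'>0$ with the following property. For each $u_0\in\HH^s_\rho$, problem
\eqref{CP} has a unique solution $u$ on $[0,T]$, and the map $u_0\mapsto u$ is
bounded from $\HH^s_\rho$ to $C([0,T],\HH^s_{\rho'})$.
\end{theorem}

By Theorem~\ref{T1}, this statement is false for every $s\geq2$ when $d\geq2$.
Task (II) is thus complete, endpoint included.

\subsubsection{The correct geometric condition}
Let $\Gamma:[0,L]\to\R^d$ be parametrised by arc length, with Lipschitz tangent.
We call $\Gamma$ a \emph{gentle arc} if $|\Gamma''|\leq1/L$ almost everywhere.
Segments of any length are gentle arcs.

\begin{theorem}\label{T4}
Let $d\geq2$ and $b\in C_b^\infty(\R^d,\R^d)$. The following are equivalent.
\begin{enumerate}
\item[(a)] For every $a\in C_b^\infty(\R^d,\R^d)$, problem \eqref{CP} with
$\A=a+ib$ is well posed in $L^2$.
\item[(b)] The field $b$ satisfies
\begin{equation}\label{GA}\tag{G}
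 \sup\Big\{\Big|\int_\Gamma b\,\Big|:\ \Gamma\text{ is a gentle arc}\Big\}<\infty\,.
\end{equation}
\end{enumerate}
When they hold, each $-i\LL_{a+ib}$ generates a strongly continuous group.
\end{theorem}

We do not give a criterion for one individual potential $a+ib$.
Theorem~\ref{T2} shows that bounded circulation along the classical trajectories of
$(D-a)^2$ is not such a criterion.

\begin{example}[Integrable decay]
Let $b=\nabla\phi+b_1$, where $\phi$ is bounded and $|b_1(x)|\leq\mu(|x|)$ with
$\mu$ non-increasing and integrable. On a gentle arc we have
$\Gamma'\cdot\Gamma'(0)\geq\cos1$, and \eqref{GA} follows. So Theorem~\ref{T4}
contains the $L^2$ results of \cite{Doi,KB} for the equation \eqref{CP}.
\end{example}

Apart from \cite{KNR,HN}, the proofs borrow several known ideas. Our WKB states are
Gaussian beams \cite{Ra}. We prescribe the state and solve for the potential, as
von Neumann and Wigner did \cite{vNW}. The positive results use a
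pseudodifferential symmetriser, following \cite{Mi2,Doi}. Its symbol comes from a
minimal-cost function of the kind used by Ma\~n\'e \cite{Ma}. The main additional
step is to smooth this function without losing the inequality it satisfies.

\subsection{Structure of the paper}
Section~\ref{SecWKB} contains the negative results: Theorems~\ref{T1} and~\ref{T2},
the necessity of \eqref{GA}, and Example~\ref{Ex1}. Section~\ref{SecE} contains the
positive ones: the sufficiency of \eqref{GA} and Theorem~\ref{T3}.

\section{WKB pseudomodes along curves}\label{SecWKB}

We fix a function $\chi\in\bigcap_{s>1}G_b^s(\R)$ with values in $[0,1]$, supported
in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Such a function exists by the
Denjoy--Carleman theorem.

\subsection{From pseudomodes to non-existence}
The transpose of $\LL_\A$ for the bilinear pairing $\int uv$ is $\LL_{-\A}$.

\begin{lemma}\label{Ldual}
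Let $X$ be a Fr\'echet space continuously embedded in $L^2$. Suppose that
$v_n\in H^2$, $z_n\in\C$ and $N_n\geq1$ satisfy
\[
 \|v_n\|\leq C\,,\qquad\|(\LL_{-\A}-z_n)v_n\|\leq Ce^{-N_n}\,,\qquad
 \Im z_n/N_n\to+\infty\,.
\]
If the linear forms $u\mapsto e^{N_n}\int uv_n$ are not equicontinuous on $X$, then
for some $u_0\in X$ problem \eqref{CP} has no solution on any interval $[0,T]$.
\end{lemma}

\begin{proof}
If $u$ is a solution on $[0,T]$, then
\[
 \frac{\dd}{\dd t}\Big(e^{iz_nt}\int u(t)v_n\Big)
 =-ie^{iz_nt}\int u(t)\,(\LL_{-\A}-z_n)v_n\,.
\]
For large $n$ this gives
$|\int u_0v_n|\leq C(e^{-T\Im z_n}+Te^{-N_n})\sup_t\|u(t)\|$, so the sequence
$e^{N_n}\int u_0v_n$ is bounded. By the Banach--Steinhaus theorem, this cannot hold
for every $u_0\in X$.
\end{proof}

\begin{remark}\label{Rdim}
It suffices to prove Theorems~\ref{T1} and~\ref{T2} for $d=2$. Indeed, extend a
planar potential to $\R^2\times\R^{d-2}$ as $(A_1,A_2,0,\dots,0)$, independent of
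the last variables. This does not increase $\|\Im\A\|_{\mathrm X}$. Take the datum
$u_0\otimes\phi$, where $\|\phi\|=1$ and $\hat\phi\in C_c^\infty(\R^{d-2})$. The
inner product in $L^2(\R^{d-2})$ of a solution with $e^{it\Delta}\phi$ would solve
the planar problem with datum $u_0$.
\end{remark}

In polar coordinates, let $\A=\alpha(r)\mathbf e_\theta$, with
$\mathbf e_\theta=(-\sin\theta,\cos\theta)$ and $\alpha$ complex-valued. For
$m\in\Z$ we have
\begin{equation}\label{radial}
 \LL_{\pm\A}\big(e^{\pm im\theta}r^{-1/2}f(r)\big)
 =e^{\pm im\theta}r^{-1/2}
 \Big(-f''+\Big(\frac mr-\alpha\Big)^2f-\frac f{4r^2}\Big)\,.
\end{equation}

\subsection{Proof of Theorem \ref{T1}}
For a large integer $n$, set
\[
 R=R_n=2^{2^n}\,,\qquad m=R^2\,,\qquad z_n=R^2+in\sqrt R\,,\qquad y=r-R\,.
\]
We work in the annulus $|y|\leq1$. All constants are independent of $n$.

\subsubsection{The phase}
Define a real function $h$ and a complex phase $\varphi$ by
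\[
 h(y)=-\frac n2\,\frac{1-\chi(n^6y)}y\,,\qquad
 \varphi(y)=\frac{\sqrt R}2\,y^2+i\int_0^yh(t)\,\dd t\,.
\]
Thus $h(y)=-\frac12n^7\tilde\chi(n^6y)$, where $\tilde\chi(t)=(1-\chi(t))/t$
belongs to $G_b^s$ for all $s>1$. By \eqref{radial}, the function
$e^{-im\theta}r^{-1/2}e^{-\varphi}$ is annihilated by $\LL_{-\A}-z_n$ wherever
\begin{equation}\label{riccati}
 \Big(\frac mr-\alpha\Big)^2=E:=z_n+\varphi'^2-\varphi''+\frac1{4r^2}\,.
\end{equation}
Since $2\sqrt R\,yh=-n\sqrt R\,(1-\chi(n^6y))$, we have
\begin{equation}\label{E}
 E=R^2+R(y^2+e_n)\,,\qquad
 Re_n=in\sqrt R\,\chi(n^6y)-ih'-h^2-\sqrt R+\frac1{4r^2}\,.
\end{equation}

\subsubsection{The potential}
We solve \eqref{riccati} for $\alpha$. With the principal square root, let
\[
 \alpha_n=\chi(y)\Big(\frac mr-\sqrt E\Big)\,,\qquad
 \A=\sum_{n\geq n_0}\alpha_n(r)\,\mathbf e_\theta\,.
\]
The terms have disjoint supports. For every $s>1$, formula \eqref{E} gives
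\[
 |e_n^{(j)}(y)|\leq C_s^{j+1}j!^s\,n^{6j+14}R^{-1/2}\,,\qquad j\geq0\,.
\]
For $\delta>0$ we have $n^{6j}\leq j!^\delta\exp(\delta n^{6/\delta})$, and $R_n$
grows faster than $\exp(n^k)$ for every $k$. Hence $e_n\to0$ uniformly, and the
functions $e_n$ obey uniform Gevrey bounds of every order $s>1$. Moreover,
\[
 \frac mr-\sqrt E=-\frac{Ry}{R+y}-\Theta(y^2+e_n)\,,\qquad
 \Theta(t):=\sqrt{R^2+Rt}-R\,,
\]
where $\Theta$ is holomorphic and bounded by $3$ in the disc $|t|<3$. Gevrey bounds
are preserved by products and by composition with analytic maps, so $\A\in G_b^s$ for
all $s>1$.

Next, $|\Im\sqrt E|\leq|\Im E|/R$, and therefore
\[
 |\Im\alpha_n|\leq nR^{-1/2}\,\mathbf 1_{\{|y|\leq n^{-6}\}}
 +Cn^{13}R^{-1}\,\mathbf 1_{\{|y|\leq1\}}\,.
\]
A line meets the annulus $|r-R|\leq w$ in a set of length at most $4\sqrt{Rw}$. The
integral of $|\Im\A|$ over any line is thus at most
\[
 \sum_{n\geq n_0}\big(4n^{-2}+Cn^{13}R_n^{-1/2}\big)\,,
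\]
which is less than $\varepsilon$ if $n_0$ is large.

\subsubsection{The pseudomodes}
Let $v_n=\chi(2y)\,e^{-im\theta}r^{-1/2}e^{-\varphi(y)}$. Equation \eqref{riccati}
holds on the support of $v_n$. The only error comes from the derivatives of
$\chi(2y)$, and $\Re\varphi\geq\sqrt R/32$ on their support. Consequently,
\[
 \|v_n\|\leq C\,,\qquad\|(\LL_{-\A}-z_n)v_n\|\leq Ce^{-N_n}\,,\qquad
 N_n:=\sqrt R/40\,,
\]
and $\Im z_n/N_n=40n$.

We test the linear forms of Lemma~\ref{Ldual} on
$g_n=\chi(y)r^{-1/2}e^{im\theta}$. The phase $\varphi$ is real for
$|y|\leq n^{-6}/2$, an interval much wider than $R^{-1/4}$. Hence
\begin{equation}\label{pairing}
 \int g_nv_n=2\pi\int\chi(2y)e^{-\varphi(y)}\,\dd y\sim(2\pi)^{3/2}R^{-1/4}\,.
\end{equation}
On a complex polydisc of radius $t\leq1$ centred in the annulus, the function
$r^{-1/2}e^{im\theta}$ is holomorphic and bounded by $CR^{-1/2}e^{CRt}$. Cauchy's
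inequalities with $t=\min(1,k/R)$ bound its derivatives of order $k$ by
$C^{k+1}R^{-1/2}(R+k)^k$. As $\chi\in G_b^2$, Leibniz's rule yields
$\|\langle D\rangle^kg_n\|\leq C^{k+1}(R+k^2)^k$. It follows that
\[
 \|\langle D\rangle^{k/2}g_n\|\leq\|g_n\|^{1/2}\|\langle D\rangle^kg_n\|^{1/2}
 \leq C^{k+1}(R^{k/2}+k^k)\,.
\]
Multiply by $\rho^k/k!$ and sum over $k$. For a small enough $\rho>0$ we obtain
$\|g_n\|_{\HH^2_\rho}\leq Ce^{N_n/2}$. In view of \eqref{pairing}, the forms are not
equicontinuous on $\HH^2_\rho$, and Lemma~\ref{Ldual} applies. \qed

\subsection{Proof of Theorem \ref{T2}}
We start from a weak-coupling computation in the manner of \cite{Si}.

\begin{lemma}\label{Lweak}
There is a real $g\in C_c^\infty((-1,1))$ such that $-\partial_x^2+ig$ has an
eigenvalue $\zeta_0$ in $L^2(\R)$ with $\Im\zeta_0>0$.
\end{lemma}

\begin{proof}
Take $g=\epsilon g_0$, with $g_0\geq0$ and $\int g_0=2$. Let $f$ be the solution of
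$-f''+igf=-\kappa^2f$ that equals $e^{-\kappa x}$ for $x\geq1$, so that
\[
 f(x)=e^{-\kappa x}+i\epsilon\int_x^\infty
 \frac{\sinh\kappa(t-x)}\kappa\,g_0(t)f(t)\,\dd t\,.
\]
For $x\leq-1$, the function $e^{\kappa x}(\kappa f-f')$ is equal to the constant
\[
 2\kappa+i\epsilon\int g_0(t)e^{\kappa t}f(t)\,\dd t
 =2\kappa+2i\epsilon-c\epsilon^2+\OO\big(|\epsilon|^2(|\kappa|+|\epsilon|)\big)\,,
\]
where $c=\iint_{x<t}(t-x)g_0(x)g_0(t)\,\dd x\,\dd t>0$. This expression is
holomorphic in $(\kappa,\epsilon)$ and vanishes at some
$\kappa=-i\epsilon+c\epsilon^2/2+\OO(\epsilon^3)$. For small $\epsilon>0$ we have
$\Re\kappa>0>\Im\kappa$. Then $f\in L^2(\R)$, and $\zeta_0=-\kappa^2$ has positive
imaginary part.
\end{proof}

\subsubsection{One ring}
For large integers $K$ and $n$, set
\[
 \lambda=n2^n\,,\qquad R=K4^n/n\,,\qquad m=\lambda R=K8^n\,,\qquad x=n(r-R)\,,
\]
and let $\A_n=-in2^{-n-1}g(x)\,\mathbf e_\theta$. With $z=\lambda^2+n^2\zeta$, the
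eigenvalue equation given by \eqref{radial} becomes $-f''+Uf=\zeta f$ on the
interval $x>-K4^n$, where
\[
 U=4^n\Big(\frac{R^2}{r^2}-1\Big)+i\frac Rr\,g-4^{-n-1}g^2-\frac1{4n^2r^2}\,,
 \qquad\frac rR=1+\frac x{K4^n}\,.
\]
The potential $U$ is real outside $[-1,1]$ and is in the limit-point case at both
ends. It tends to $ig$ locally uniformly as $\min(K,n)\to\infty$.

For $\Im\zeta>0$, let $f_+$ and $f_-$ be the solutions that are square integrable at
the right and left ends respectively, normalised by $f_\pm(\pm1)=1$. For every
$\ell>1$, the number $f_+'(1)$ lies in Weyl's disc for the interval $[1,\ell]$. As
$\min(K,n)\to\infty$, this disc converges to the disc of the free equation, which
shrinks to a point as $\ell\to\infty$. Thus $f_+'(1)$ converges to its free value,
locally uniformly in $\zeta$. The same holds for $f_-'(-1)$.

The Wronskian of $f_+$ and $f_-$ therefore converges locally uniformly to the
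corresponding Wronskian for $-\partial_x^2+ig$. The limit vanishes at $\zeta_0$ but
not for $\Im\zeta>\|g\|_\infty$. By Hurwitz's theorem, there is $n_0$ such that for
$K,n\geq n_0$ the Wronskian has a zero with $|\zeta-\zeta_0|<\frac12\Im\zeta_0$.

Fix $K=n_0$. For $n\geq n_0$ we have found $v_n\in L^2(\R^2)$ and $z_n$ with
\[
 \LL_{-\A_n}v_n=z_nv_n\,,\qquad\|v_n\|=1\,,\qquad\Im z_n\geq cn^2\,,\qquad
 |z_n|\leq Cn^24^n\,.
\]
The equation also holds at the origin, near which $v_n$ is a multiple of
$J_m(\sqrt{z_n}\,r)e^{-im\theta}$. The derivatives of order $j$ of $\A_n$ are
$\OO(n^{j+1}2^{-n})$, so the sequence $(\A_n)$ is bounded in $C_b^\infty$. Elliptic
regularity then gives
\begin{equation}\label{sob}
 \|v_n\|_{H^k}\leq C_k(n2^n)^k\,.
\end{equation}
The integral of $|\A_n|$ over a line is at most $Cn2^{-n}\sqrt{R/n}=C\sqrt K$.

\subsubsection{Infinitely many rings}
We use a sparse superposition, as in \cite{Bo}. Choose $d_n$ such that the $H^1$
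norm of $v_n$ outside the disc of radius $d_n$ is at most $e^{-n^2}$. Translate
$\A_n$ and $v_n$ to the centre $c_n=(t_n,t_n^2)$, and let $\mathbb D_n$ be a closed
disc about $c_n$ containing the support of $\A_n$. If $t_n$ increases fast enough,
then
\begin{itemize}
\item the discs have disjoint projections on the first axis;
\item each $c_n$ is at distance more than $d_n$ from all the other discs;
\item no line meets three discs.
\end{itemize}
For the last point, note that the lines meeting two of the earlier discs lie in a
set $\{|x_2|\leq C(1+|x_1|)\}$, which $\mathbb D_n$ avoids when $t_n$ is large.

The sum $\A=\sum_n\A_n$ is purely imaginary and belongs to $C_b^\infty$, and the
integrals of $|\A|$ over lines are bounded. The operator $\LL_{-\A}-\LL_{-\A_n}$ has
order one, with uniformly bounded coefficients supported in the other discs. Hence
$\|(\LL_{-\A}-z_n)v_n\|\leq Ce^{-n^2}$. We apply Lemma~\ref{Ldual} with $X=H^\infty$
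and $N_n=n^{3/2}$. The $n$-th form takes the value $e^{N_n}$ at $\overline{v_n}$, so
\eqref{sob} rules out equicontinuity. \qed

\subsection{Proof of Theorem \ref{T4}: necessity}
Assume that \eqref{GA} fails. We build a real potential that guides waves along arcs
of large circulation. Let $M,R\geq1$ be given. All constants below depend only on
$b$, $d$ and the number of derivatives taken.

\subsubsection{Choosing the arc}
After a rotation about the origin, a gentle arc of length $L$ is a graph
$x'=\gamma(x_1)$, $x_1\in I$, where $x=(x_1,x')$ and
\[
 |I|\leq L\,,\qquad|\gamma'|\leq2\,,\qquad|\gamma''|\leq C/L\,.
\]
Extend $\gamma$ affinely to $\R$ and convolve it with a fixed even mollifier. This
changes $\gamma$ and $\gamma'$ by $\OO(1/L)$, and hence the circulation of $b$ by
$\OO(1)$. So there are smooth graphs with $|\gamma'|\leq2$ and
$\gamma^{(j)}=\OO(1/L)$ for all $j\geq2$, whose circulation over $I$ is arbitrarily
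large in modulus. Then $L$ is arbitrarily large too.

For an interval $J\subset I$ and $y\in\R^{d-1}$, let $\mathcal I(J,y)$ be the
circulation of $b$ along the graph of $\gamma+y$ over $J$. The function
\[
 \mu(\ell)=\sup\{|\mathcal I(J,y)|:\ J\subset I,\ |J|\leq\ell,\ y\in\R^{d-1}\}
\]
is continuous and vanishes at $0$. Put $M'=2M+6R\|b\|_\infty+1$. We choose the graph
so that $|\mathcal I(I,0)|\geq M'$ and $L\geq M'^{100}$, with $L$ large. We then
choose $\ell$ with $\mu(\ell)=M'$, and $J,y$ with $|J|\leq\ell$ and
$|\mathcal I(J,y)|\geq M'-1$.

The part of $J$ in $[-R,R]$ contributes at most $6R\|b\|_\infty$. So there is an
interval $[p,q]\subset J\setminus(-R,R)$ with $|\mathcal I([p,q],y)|\geq M$.
Replacing $\gamma$ by $\gamma+y$, and reversing the $x_1$-axis if necessary, we may
assume that $\mathcal I([p,q],0)\leq-M$.

We now use the coordinates $(x_1,y)$, where $y=x'-\gamma(x_1)$, and define
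\[
 G(x_1,y)=\int_p^{x_1}b(t,\gamma(t)+y)\cdot(1,\gamma'(t))\,\dd t\,,\qquad
 p-4\leq x_1\leq q+4\,.
\]
Then $G(q,0)\leq-M$ and $|G|\leq CL^{1/100}$ for all $y$. The derivatives of $G$
that involve $x_1$ are $\OO(1)$, and the other ones are $\OO(L)$. We use the
interpolation inequality
\begin{equation}\label{interp}
 \|\partial^\nu f\|_\infty\leq C\|f\|_\infty^{1-|\nu|/k}\|f\|_{C^k}^{|\nu|/k}\,,
 \qquad|\nu|\leq k\,,
\end{equation}
which holds on the whole space and on unit balls. Applied in $y$ with $k=100|\nu|$,
it shows that all derivatives of $G$ are $\OO(L^{1/50})$.

\subsubsection{The phase and the real potential}
We work in the tube $\mathcal T=\{p-4\leq x_1\leq q+4,\ |y|\leq1\}$. In this step,
every $\OO$ bound also holds for all derivatives. Set
\[
 \bt=\frac{(1,\gamma')}{\langle\gamma'\rangle}\,,\qquad
 \sigma=\int_p^{x_1}\langle\gamma'(t)\rangle\,\dd t+\bt\cdot(0,y)\,,\qquad
 \Psi=G+L^{1/4}|y|^2\,,\qquad\bn=b-\nabla\Psi\,,
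\]
where gradients are taken in the variables $x$. The derivative along $(1,\gamma')$
is $\partial_{x_1}$ at fixed $y$, and a direct computation gives
\begin{equation}\label{geom}
 \bt\cdot\bn=0\,,\qquad\bn=\OO(L^{1/4})\,,\qquad
 \nabla\sigma-\bt=\big(\partial_{x_1}\bt\cdot(0,y)\big)\mathbf e_1=\OO(1/L)\,.
\end{equation}
Consider the WKB state $U=e^{iL\sigma-\Psi}$. Its factor $e^{-G}$ is the complex
gauge that removes the tangential component of $ib$. With $\bk=L\nabla\sigma-a$, we
have $(D-\A)U=(\bk-i\bn)U$ and
\[
 \LL_\A U=\big(|\bk|^2-|\bn|^2-\dive\bn-2i\,\bk\cdot\bn-i\dive\bk\big)U\,.
\]
We choose
\[
 a=L(\nabla\sigma-\bt)-\varkappa\,\bt\,,\qquad
 \varkappa=\frac{|\bn|^2+\dive\bn}{2L}=\OO(L^{-1/2})\,.
\]
Then $a$ is real, $a=\OO(1)$ and $\bk=(L+\varkappa)\bt$. Hence
\begin{equation}\label{helm}
 \LL_\A U=(L^2+\varkappa^2-i\dive\bk)U=(L^2+\OO(1))U\,.
\end{equation}
Finally, we multiply $a$ by a cut-off function with uniformly bounded derivatives,
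supported in $\mathcal T$ and equal to $1$ on
$\{p-3\leq x_1\leq q+3,\ |y|\leq\frac12\}$.

\subsubsection{The wave packet}
For $0\leq t\leq t_*:=\sigma(q,0)/(2L)$, let
\[
 u(t)=e^{-iL^2t}\,\chi(\sigma-2Lt)\,\chi(2|y|)\,U\,.
\]
Note that $t_*\leq2$. Define $X(t)\in[p,q]$ by $\sigma(X(t),0)=2Lt$. On the support
of $u(t)$ we have $|x_1-X(t)|\leq2$ and $|G-G(X(t),0)|\leq C+CL^{1/50}|y|$. Since the
Gaussian factor has width $L^{-1/8}$, it follows that
\begin{equation}\label{size}
 \|u(t)\|\asymp\|U\|_{L^2(\operatorname{supp}u(t))}\asymp
 L^{-(d-1)/16}e^{-G(X(t),0)}\,.
\end{equation}
For any function $f$,
\[
 \LL_\A(fU)=f\LL_\A U+\big(2Df\cdot(\bk-i\bn)-\Delta f\big)U\,.
\]
By \eqref{geom}, $\nabla\sigma\cdot(\bk-i\bn)=L+\OO(1)$. Hence the terms of
$(i\partial_t-\LL_\A)u$ in which only $\chi(\sigma-2Lt)$ is differentiated add up to
$\OO(|U|)$. The terms in which $\chi(2|y|)$ is differentiated are $\OO(L|U|)$. They
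are supported in $|y|\geq\frac14$, where $|U|\leq e^{-G(X(t),0)-L^{1/4}/20}$.
Together with \eqref{helm} and \eqref{size}, this proves
\begin{equation}\label{packet}
 \|(i\partial_t-\LL_\A)u(t)\|\leq C\|u(t)\|\,,\qquad
 \|u(t_*)\|\geq C^{-1}e^M\|u(0)\|\,.
\end{equation}

Carry out this construction for $M=1,2,\dots$, each time with $R$ so large that the
new tube is disjoint from the previous ones. The sum $a$ of the resulting potentials
belongs to $C_b^\infty$, and \eqref{packet} holds for every $M$ with the single
potential $\A=a+ib$. If $-i\LL_\A$ generated a semigroup, Duhamel's formula and
Gronwall's lemma would bound $\|u(t_*)\|/\|u(0)\|$ independently of $M$. So (a)
fails. \qed

\subsection{Verification of Example \ref{Ex1}}\label{SecEx}
On a line at distance $p$ from the origin, the circulation of $\Im\A$ over a segment
is $\pm p\int\langle r\rangle^{-3/2}\cos r\,\dd t$, where $r=\sqrt{p^2+t^2}$. This is
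bounded for $p\leq1$. For $p\geq1$, the range $|t|\leq\sqrt p$ contributes at most
$2$. For $t\geq\sqrt p$ we take $r$ as the variable. The function $\cos r$ then
carries the weight $p\langle r\rangle^{-3/2}r/t$, which is decreasing and at most
$1$, so the integral over any subinterval is at most $2$ in modulus. The range
$t\leq-\sqrt p$ is symmetric. Thus \eqref{TM} holds.

In \eqref{radial} we have $\alpha=(1-ir^{-1/2})\cos r+\OO(r^{-2})$, together with
derivatives. Take $R=2\pi n+\pi/4$ and $m=\lfloor R^2/\sqrt2\rfloor$, and put
$V=(m/r-\alpha)^2$. Then $\Im V(R)\sim R^{1/2}$ and, for $|y|\leq1$,
\[
 V(R+y)=V(R)+\Omega^2y^2+\OO(R^{1/2}|y|+R|y|^3)\,,\qquad\Omega=\sqrt{R/2}\,.
\]
Hence $v=e^{im\theta}r^{-1/2}\chi(y)e^{-\Omega y^2/2}$, with $y=r-R$, and
$z=V(R)+\Omega$ satisfy $\|(\LL_\A-z)v\|\leq CR^{1/4}\|v\|$. If $-i\LL_\A$ generated
a semigroup, we would have $\|(\LL_\A-z)v\|\geq c(\Im z-C)\|v\|$. This is impossible
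as $n\to\infty$.

\section{Symmetrisers and well-posedness}\label{SecE}

Let $\Op$ denote the Weyl quantisation and $S^m_{\rho,\delta}$ the usual symbol
classes, with estimates uniform in $x\in\R^d$. We abbreviate
$S^m:=S^m_{5/12,\,1/12}$. We use three facts from
\cite[Thms.~18.5.4, 18.6.3 and 18.6.8]{Ho}.
\begin{itemize}
\item In the expansion of the Weyl product of symbols in $S^m$ and $S^{m'}$, the
remainder after the terms of order less than $j$ belongs to $S^{m+m'-j/3}$.
\item Operators in $\Op S^m$ are bounded from $H^{\sigma+m}$ to $H^\sigma$ for every
$\sigma\in\R$.
\item If $q\in S^{2/3}$ is real and bounded from below, then $\Op q$ is bounded from
below (the Fefferman--Phong inequality).
\end{itemize}
The Weyl symbol of $\LL_\A$ is $p-iW-|b|^2$, where
\[
 v=\xi-a(x)\,,\qquad p=|v|^2\,,\qquad W=2b(x)\cdot v\,.
\]
Let $H=\{p,\cdot\}$ be the Hamilton vector field of $p$.

\subsection{From a symbol to a symmetriser}

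\begin{proposition}\label{Psym}
Let $F\in S^0$ be real, and assume that $w:=2W-HF\in S^\kappa$ with
$\frac12\leq\kappa<1$. Then there is a self-adjoint $Q\in\Op S^0$ such that
$Q\geq c>0$ and
\[
 \mathcal K:=i(\LL_\A^*Q-Q\LL_\A)\in\Op S^\kappa\,.
\]
If $\kappa=\frac12$ and $w$ is bounded from below, then $\mathcal K$ is bounded from
above.
\end{proposition}

\begin{proof}
Subscripts denote derivatives, and repeated indices are summed. The commutator with
$-\Delta$ is given exactly by the Poisson bracket, while $p-|\xi|^2$ and $W$ belong
to $S^1$ and are affine in $\xi$. For any $q\in S^0$, the symbol of
$i(\LL_\A^*\Op q-\Op q\,\LL_\A)$ is therefore
\begin{equation}\label{symb}
 (H-2W)q+\tfrac14W_{x_jx_k}q_{\xi_j\xi_k}\qquad\text{modulo }S^0\,.
\end{equation}
The second term has order $1/6$, so it needs a corrector. We take
\[
 q=e^F\,,\qquad q_1=-\tfrac18F_{x_jx_k}q_{\xi_j\xi_k}\in S^{-2/3}\,,\qquad
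 Q=\Op(q+q_1)+C_0\langle D\rangle^{-2}\,.
\]
Let $4c=\inf q$. Then $\Op(q+q_1)$ equals $2c+(\Op\sqrt{q-2c})^2$ modulo
$\Op S^{-1/3}$, so $Q\geq c$ if $C_0$ is large. The last term of $Q$ contributes an
element of $\Op S^0$ to $\mathcal K$. Since $(H-2W)q=-wq$ and
$(H-2W)q_1\in S^{5/12}$, formula \eqref{symb} gives $\mathcal K\in\Op S^\kappa$.

Now let $\kappa=\frac12$. We differentiate $HF=2W-w$ twice in $x$, using that the
$x$-derivatives of $p$ are in $S^1$. We also differentiate $(H-2W)q=-wq$ twice in
$\xi$, using that $W_{\xi_j}$ and the first derivatives of $p_{\xi_j}$ are in $S^0$.
This gives
\[
 HF_{x_jx_k}-2W_{x_jx_k}\in S^{3/4}\,,\qquad(H-2W)q_{\xi_j\xi_k}\in S^{-1/3}\,.
\]
As $q_{\xi_j\xi_k}\in S^{-5/6}$ and $F_{x_jx_k}\in S^{1/6}$, we get
\[
 (H-2W)q_1+\tfrac14W_{x_jx_k}q_{\xi_j\xi_k}\in S^0\,.
\]
Moreover, $W_{x_jx_k}(q_1)_{\xi_j\xi_k}\in S^0$. Hence $\mathcal K+\Op(wq)$ is
bounded, and the Fefferman--Phong inequality applies to $wq\in S^{1/2}$.
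\end{proof}

\subsection{Averaging along the magnetic flow}
In the variables $(x,v)$, the flow $\Phi_t$ of $H$ solves
\[
 \dot x=2v\,,\qquad\dot v=2B(x)v\,,\qquad B_{jk}=\partial_ja_k-\partial_ka_j\,,
\]
and it preserves $|v|$. The function $G_t=\int_0^tW\circ\Phi_{t'}\,\dd t'$ is the
circulation of $b$ along the trajectory. For large $\lambda\in2^{\mathbb N}$, set
\[
 \tau=\lambda^{-1/2}\,,\qquad
 \mathcal U_\lambda=\{\lambda/4<|v|<4\lambda\}\,,\qquad
 \mathcal V_\lambda=\{\lambda/2<|v|<2\lambda\}\,.
\]
We write $\tilde\partial$ for derivatives in the rescaled variables $(x,\tau v)$. All
constants are independent of $\lambda$.

\begin{lemma}\label{Lav}
Assume that $|G_t|\leq C$ on $\mathcal U_\lambda$ for $0\leq t\leq\tau$. Let
$0<\delta\leq\frac1{12}$, and let $f_\lambda$ be real functions on
$\mathcal V_\lambda$ with
$|\tilde\partial^\nu f_\lambda|\leq C_\nu\lambda^{\delta|\nu|}$ for all $\nu$. Then
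there is a real $F\in S^0_{1/2-\delta,\,\delta}$ such that
$w=2W-HF\in S^{1/2}_{1/2-\delta,\,\delta}$. If moreover
\begin{equation}\label{sub}
 f_\lambda\circ\Phi_\tau-f_\lambda\leq2G_\tau+C\tau\qquad\text{on }
 \mathcal V_\lambda\,,
\end{equation}
then $w$ is bounded from below.
\end{lemma}

\begin{proof}
In the variables $(x,\eta)=(x,\tau v)$ and the time $t/\tau$, the flow is generated
by the field $(2\eta,2\tau B(x)\eta)$. All derivatives of positive order of this
field are bounded on $\mathcal U_\lambda$, because $\tau|\eta|<4$ there. The same is
then true of the rescaled maps $\Phi_t$ for $0\leq t\leq\tau$. It follows that
$\tilde\partial^\nu G_t=\OO(\lambda^{1/2})$ on $\mathcal U_\lambda$ for all $\nu$.
Since $G_t$ is bounded, \eqref{interp} improves this to
$\tilde\partial^\nu G_t=\OO(\lambda^{\delta|\nu|})$ on $\mathcal V_\lambda$. The
functions $f_\lambda\circ\Phi_t$ obey the same bounds.

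Define
\[
 F_\lambda=\frac1\tau\int_0^\tau(f_\lambda\circ\Phi_t-2G_t)\,\dd t\,.
\]
From $HG_t=W\circ\Phi_t-W$ we obtain
\begin{equation}\label{wl}
 2W-HF_\lambda=\lambda^{1/2}\big(2G_\tau+f_\lambda-f_\lambda\circ\Phi_\tau\big)\,.
\end{equation}
Take $0\leq\psi_0\in C_c^\infty((\frac12,2))$ with
$\sum_{j\in\Z}\psi_0(2^{-j}t)=1$ for $t>0$. Let
$F=\sum_\lambda\psi_0(|v|/\lambda)F_\lambda$, where the sum runs over large dyadic
$\lambda$. The cut-off functions are annihilated by $H$. So for large $|v|$ the
symbol $w$ is the corresponding convex combination of the functions \eqref{wl}. The
substitution $v=\xi-a(x)$ preserves the symbol classes, and all the claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{T4}: sufficiency}
Assume \eqref{GA} and fix $a$. A trajectory in $\mathcal U_\lambda$ of duration at
most $\tau$ has length $\OO(\lambda^{1/2})$ and curvature $\OO(1/\lambda)$. It is a
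gentle arc for large $\lambda$, so the first hypothesis of Lemma~\ref{Lav} holds. We
now construct functions $f_\lambda$ satisfying \eqref{sub}, with $\delta=\frac1{12}$.

\subsubsection{A deconvolution}
Smoothing a cost function also smooths the field $b$, and we compensate for this in
advance. Let $\phi\geq0$ be a smooth radial function on $\R^{2d}$ of integral one,
supported in the unit ball. Put $\phi_0(\zeta)=\int\phi(\zeta,\eta)\,\dd\eta$. Choose
a real $\psi\in\mathscr S(\R^d)$ with $\hat\phi_0\hat\psi=1$ near the origin. Let
$\epsilon=\lambda^{-1/12}$, and let a superscript $\epsilon$ denote the
$L^1$-normalised rescaling to the scale $\epsilon$.

Translates of gentle arcs are gentle. Hence $\tilde b=\psi^\epsilon*b$ satisfies
\eqref{GA}, with a bound independent of $\lambda$. The function $\phi_0*\psi$ has
integral one, and all its moments of positive order vanish. Taylor's formula gives
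\begin{equation}\label{deconv}
 \|\phi_0^\epsilon*\tilde b-b\|_\infty\leq C\epsilon^{12}=C/\lambda\,.
\end{equation}

\subsubsection{The minimal cost}
Let $K=4\|B\|_\infty+2$. We call a Lipschitz path
$(X,Y):[-T,0]\to\mathcal U_\lambda$, $T\geq0$, \emph{controlled} if $\dot X=2Y$ and
$|\dot Y|\leq K\lambda$. Its \emph{cost} is
\[
 \int_{-T}^0\big(4\tilde b(X)\cdot Y+C_1\big)\,\dd t=2\int_X\tilde b+C_1T\,.
\]
During one unit of time, the curve $X$ has length at most $8\lambda$ and curvature at
most $8K/\lambda$. It is therefore a union of $\lceil64K\rceil$ gentle arcs. So we can
fix $C_1$, independent of $\lambda$, such that every cost is at least $-C_1$.

Let $f(x,v)$ be the infimum of the costs of the controlled paths that end at $(x,v)$.
Then $-C_1\leq f\leq0$. A controlled path remains controlled when we add
$(\zeta+2t\eta,\eta)$ with $\zeta$ and $\eta$ small, and its cost varies
continuously. Thus $f$ is upper semicontinuous, and in particular measurable. By
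concatenation, every controlled path satisfies
\begin{equation}\label{dpp}
 f(\text{end point})-f(\text{starting point})\leq\text{cost}\,.
\end{equation}

\subsubsection{Smoothing}
For $(x,v)\in\mathcal V_\lambda$, define
\[
 f_\lambda(x,v)=\iint f(x+\zeta,v+\lambda^{1/2}\eta)\,
 \phi^\epsilon(\zeta,\eta)\,\dd\zeta\,\dd\eta\,.
\]
Then $|\tilde\partial^\nu f_\lambda|\leq C_\nu\lambda^{|\nu|/12}$. To prove
\eqref{sub}, let $(x(t),v(t))=\Phi_t(x,v)$, and let $(\zeta(t),\eta(t))$ solve
\begin{equation}\label{rot}
 \dot\zeta=2\lambda^{1/2}\eta\,,\qquad\dot\eta=-2\lambda^{1/2}\zeta\,,
\end{equation}
starting in the support of $\phi^\epsilon$. The path
$(X,Y)=(x+\zeta,v+\lambda^{1/2}\eta)$ stays in $\mathcal U_\lambda$ and satisfies
\[
 \dot X=2Y\,,\qquad|\dot Y|=|2Bv-2\lambda\zeta|\leq K\lambda\,.
\]
Up to a shift of time, its restriction to $[0,\tau]$ is controlled.

Apply \eqref{dpp} to this path, and integrate over $(\zeta(0),\eta(0))$ against
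$\phi^\epsilon$. The flow \eqref{rot} consists of rotations, so it preserves the
measure $\phi^\epsilon\,\dd\zeta\,\dd\eta$. The left-hand side thus becomes
$f_\lambda\circ\Phi_\tau-f_\lambda$. On the right-hand side, the term
$\tilde b(x+\zeta)\cdot\eta$ has mean zero, because $\phi$ is even in $\eta$. We
obtain
\[
 f_\lambda\circ\Phi_\tau-f_\lambda\leq\int_0^\tau
 \big(4(\phi_0^\epsilon*\tilde b)(x(t))\cdot v(t)+C_1\big)\,\dd t\,.
\]
By \eqref{deconv}, this implies \eqref{sub}.

\subsubsection{Conclusion}
Lemma~\ref{Lav} and Proposition~\ref{Psym} provide an equivalent inner product
$\langle Q\cdot,\cdot\rangle$ on $L^2$ such that
\[
 2\Re\langle Q(-i\LL_\A)u,u\rangle=\langle\mathcal Ku,u\rangle
 \leq C\langle Qu,u\rangle\,,\qquad u\in H^2\,.
\]
For large $\mu>0$, the operator $\mu+i\LL_\A$ is therefore injective with closed
range. The potential $-\A$ satisfies the same hypotheses, so the transpose
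$\mu+i\LL_{-\A}$ is injective too. Thus $\mu+i\LL_\A$ is onto, and $-i\LL_\A$
generates a semigroup by the Lumer--Phillips theorem. Complex conjugation transforms
$i\LL_{a+ib}$ into $-i\LL_{-a+ib}$, which is also a generator. Hence the semigroup
extends to a group. \qed

\subsection{Proof of Theorem \ref{T3}}
Let $\vartheta=1/s\in(\frac12,1)$ and $\Lambda=\langle D\rangle^\vartheta$.
Conjugation by $e^{\rho\Lambda}$ is a standard tool in Gevrey classes; see
\cite{KB}. We prove the estimate that we need.

\begin{lemma}\label{Lgev}
Let $f\in G_b^s$. There is $\rho_0>0$ such that, for $\sigma\in\R$ and
$0\leq\rho\leq\rho_0$, the operator $e^{\rho\Lambda}fe^{-\rho\Lambda}-f$ maps
$H^\sigma$ to $H^{\sigma+1-\vartheta}$ with norm at most $C_\sigma\rho$.
\end{lemma}

\begin{proof}
Using the integer translates of a smooth cut-off in frequency, write
$f=\sum_{k\in\Z^d}f_k$ with $\hat f_k$ supported in $k+[-1,1]^d$. The Gevrey bounds
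give $\|f_k\|_\infty\leq Ce^{-c|k|^\vartheta}$. Up to a constant, the Fourier kernel
of
$\langle D\rangle^{\sigma+1-\vartheta}(e^{\rho\Lambda}f_ke^{-\rho\Lambda}-f_k)
\langle D\rangle^{-\sigma}$ is $\hat f_k(\xi-\eta)\,n(\xi-\eta,\eta)$, where
\[
 n(\zeta,\eta)=\langle\eta+\zeta\rangle^{\sigma+1-\vartheta}
 \langle\eta\rangle^{-\sigma}
 \Big(e^{\rho\langle\eta+\zeta\rangle^\vartheta-\rho\langle\eta\rangle^\vartheta}
 -1\Big)\,.
\]
The quantity $|\langle\eta+\zeta\rangle^\vartheta-\langle\eta\rangle^\vartheta|$ is
bounded both by $|\zeta|^\vartheta$ and by
$C\langle\zeta\rangle^2\langle\eta\rangle^{\vartheta-1}$. By Peetre's inequality, $n$
and its $\zeta$-derivatives are
$\OO(\rho\langle\zeta\rangle^je^{\rho|\zeta|^\vartheta})$ for some $j=j(\sigma)$,
uniformly in $\eta$.

After a cut-off in $\zeta$ near $k+[-1,1]^d$, Fourier inversion gives
\[
 n(\zeta,\eta)=\int e^{iy\cdot\zeta}n_y(\eta)\,\dd y\,,\qquad
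 \int\|n_y\|_\infty\,\dd y\leq C\rho\langle k\rangle^je^{\rho|k|^\vartheta}\,.
\]
Our operator is then $\int f_k(\cdot+y)\,n_y(D)\,\dd y$. Its norm on $L^2$ is at most
$C\rho\langle k\rangle^je^{(\rho-c)|k|^\vartheta}$. We take $\rho_0=c/2$ and sum over
$k$.
\end{proof}

Fix $\kappa\in(\frac12,\vartheta)$, and then $\delta\in(0,\frac1{12}]$ with
$\frac12+2\delta\leq\kappa$. We apply Lemma~\ref{Lav} to the potential $ib$, with
$f_\lambda=0$. The trajectories are now straight, so the hypothesis on $G_t$ follows
from \eqref{TM}. We get a real $F\in S^0_{1/2-\delta,\,\delta}$ with
\[
 4b\cdot\xi-\{|\xi|^2,F\}\in S^{1/2}\,.
\]
Since $p-|\xi|^2\in S^1_{1,0}$, its Poisson bracket with $F$ belongs to
$S^{1/2+2\delta}$. Hence $2W-HF\in S^\kappa$ for the full potential $\A$. Let $Q$ be
given by Proposition~\ref{Psym}. As $[Q,\Lambda^{1/2}]$ has order
$\frac\vartheta2-\frac13$, we have
\[
 \Re\langle Q\Lambda U,U\rangle\geq c\|U\|_{H^{\vartheta/2}}^2-C\|U\|^2\,.
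\]

We may assume that $\rho$ is small. Set $\rho(t)=\rho e^{-Nt}$ and
$U=e^{\rho(t)\Lambda}u$. Equation \eqref{CP} becomes $\mathscr PU=0$, where
\[
 \mathscr P=\partial_t+i\LL_\A+\mathcal R(t)+N\rho(t)\Lambda\,,\qquad
 \mathcal R(t)=i\big(e^{\rho(t)\Lambda}\LL_\A e^{-\rho(t)\Lambda}-\LL_\A\big)\,.
\]
By Lemma~\ref{Lgev}, $\mathcal R(t)$ maps $H^{\sigma+\vartheta}$ to $H^\sigma$ with
norm at most $C_\sigma\rho(t)$. For $U\in C^1([0,T],H^\infty)$ it follows that
\[
 \frac{\dd}{\dd t}\langle QU,U\rangle\leq C\|U\|^2_{H^{\kappa/2}}
 +(C-cN)\rho(t)\|U\|^2_{H^{\vartheta/2}}+CN\|U\|^2+C\|\mathscr PU\|\,\|U\|\,.
\]
Choose $N$ with $cN\geq C+1$. Since $\kappa<\vartheta$, the first two terms on the
right add up to at most $C_T\|U\|^2$. Gronwall's lemma gives
\begin{equation}\label{energy}
 \sup_{0\leq t\leq T}\|U(t)\|\leq
 C_T\Big(\|U(0)\|+\int_0^T\|\mathscr PU\|\,\dd t\Big)\,.
\end{equation}

After the substitution $t\mapsto T-t$, the transpose of $\mathscr P$ has the same
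form, with $-\A$ and $\rho(T-t)$ in place of $\A$ and $\rho(t)$. For $N$ large it
also satisfies \eqref{energy}. Thus
$\|g(0)\|\leq C_T\int_0^T\|{}^t\mathscr Pg\|\,\dd t$ for all
$g\in C^1([0,T],H^\infty)$ with $g(T)=0$. By the Hahn--Banach theorem, there is a weak
solution $U\in L^\infty([0,T],L^2)$ of
\[
 \mathscr PU=0\,,\qquad U(0)=e^{\rho\Lambda}u_0\,,
\]
with norm at most $C_T\|u_0\|_{\HH^s_\rho}$. Then $u=e^{-\rho(t)\Lambda}U$ solves
\eqref{CP} and is bounded in $\HH^s_{\rho(T)}$. By the equation, $u$ is Lipschitz with
values in $L^2$. By interpolation, it is continuous with values in $\HH^s_{\rho'}$ for
$\rho'=\rho(T)/2$.

For uniqueness, let $u$ be a solution on $[0,T]$ with $u_0=0$, and let
$0<t_0\leq T$. For $g_0\in\HH^s_\rho$, let $g$ be the solution just constructed for
the potential $-\A$ and the datum $g_0$. The function $t\mapsto\int u(t)g(t_0-t)$ is
constant, so $\int u(t_0)g_0=0$. Since $\HH^s_\rho$ is dense in $L^2$, we conclude
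that $u(t_0)=0$. \qed

\end{document}
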